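\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb,enumerate}
\usepackage[text={6in,9in},centering]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\N{\mathbb N}
\def\EE{\mathbb E}
\def\E{\mathcal E}
\def\M{\mathcal M}
\def\eps{\varepsilon}

\begin{document}

\title{Embeddings of nonlinear self-conformal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

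\begin{abstract}
    We prove that a nonlinear self-conformal set in the plane has only finitely many conformal embeddings of a given size into an invariant set of an expanding conformal system, unless some embedding can be slid along analytic arcs inside the target. No Diophantine condition is needed, nor any assumption on the dimensions or on the separation of the embedded set.

    It follows that every $C^1$ embedding of a nonlinear analytic Cantor set into another analytic Cantor set is piecewise analytic, sends periodic points to preperiodic points, and forces the multipliers to be commensurable. This establishes nonlinear counterparts of the logarithmic commensurability theorem and of the embedding conjecture of Feng, Huang and Rao. We give applications to continued fractions and to Julia sets.
\end{abstract}

\maketitle

\section{Introduction}

A fractal generated by a dynamical system contains small copies of itself, and it contains the fractals generated by its subsystems. One expects that it contains little else. If one such set is placed inside another by a map respecting the fine geometry, then the two systems should be related, and the map should come from a short list.

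For linear constructions this expectation goes back to Furstenberg's theorem on sets invariant under $\times2$ and $\times3$~\cite{Fur67}. Feng and Wang~\cite{FW09} and Elekes, Keleti and M\'ath\'e~\cite{EKM10} showed that, under separation conditions, the ratio of a similitude sending a self-similar set into itself is logarithmically commensurable with the defining ratios. Algom and Hochman~\cite{AH19} and Xiao~\cite{Xiao} obtained such restrictions for Bedford-McMullen carpets. The problem is harder when the source and the target are different sets. Feng, Huang and Rao~\cite{FHR14} conjectured that an affine embedding between totally disconnected self-similar sets again forces commensurability. For separated subsets of the line, the homogeneous case follows from the work of Shmerkin~\cite{Shm19} and Wu~\cite{Wu19}. Inhomogeneous systems were treated under Diophantine conditions by Algom, Hochman and Wu~\cite{AHW24} and by Shmerkin and Usuki~\cite{SU26}.

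In the nonlinear setting, most of what is known concerns maps which carry a piece of one set \emph{onto} a piece of another; see~\cite{Sul86,PU10} for conformal repellers and~\cite{LP97,DFG22,JX23} for Julia sets. A typical result is the following finiteness theorem of Levin, which we quote in the form given in~\cite{JX23}.

\begin{theorem}[\cite{Lev90}]\label{thm:levin}
    Let $J$ be the Julia set of a rational map, other than the sphere, a circle or a circular arc, and let $U$ be a domain meeting $J$. If univalent maps $\sigma_n$ on $U$ satisfy $\sigma_n^{-1}(J)=J\cap U$ and converge to the identity, then $\sigma_n=\id$ for all large $n$.
\end{theorem}

The proof uses the fact that the maps $\sigma_n$ can be composed with one another, so that one small displacement can be repeated many times. This is impossible for embeddings of one set into a larger one, whose images are typically null for every natural measure on the target. Obstructions to such embeddings are available in special situations, for example when the target is invariant under $\times n$~\cite{HS15}, but we are not aware of a description of them in general. The purpose of this paper is to give one when the source is nonlinear. We first describe the sources and the targets.

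\begin{definition}
    Let $\Omega\subset\C$ be a bounded simply connected domain. A \emph{conformal iterated function system} (IFS) on $\Omega$ is a finite family $\Psi=\{\psi_i\}$ of univalent maps $\Omega\to\Omega$ with relatively compact images. Its attractor $F=\bigcup_i\psi_i(F)$ is called a \emph{self-conformal set}, and is always assumed to have more than one point. We call $\Psi$ \emph{linear} if there is a univalent map $\chi$ on $\Omega$ such that every $\chi\psi_i\chi^{-1}$ is affine, and \emph{nonlinear} otherwise. A non-empty compact set $K\subset\Omega$ is \emph{invariant} if $\psi_i(K)\subset K$ for all $i$.
\end{definition}

The attractor is the smallest invariant set, and it is the main example. Real analytic systems on an interval are included by complexification. For a word $u=u_1\cdots u_n$ we write $\psi_u=\psi_{u_1}\circ\cdots\circ\psi_{u_n}$. The derivatives of these maps at their fixed points are the \emph{multipliers} of $\Psi$.

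\begin{definition}\label{def:magnifiable}
    A compact set $E\subset\C$ is \emph{magnifiable} if there is $C\geq1$ such that for all $q\in E$ and $0<r\leq1$ one can find a univalent map $T$ on $B(q,r)$ with
    \[
        T(E\cap B(q,r))\subset E\quad\text{and}\quad C^{-1}\leq r|T'(q)|\leq C.
    \]
    We call $T$ a \emph{magnification} of $B(q,r)$.
\end{definition}

The basic example is a compact set $E$ with an \emph{expanding map}, by which we mean a map $T$ holomorphic near $E$ such that $T(E)\subset E$ and $|(T^m)'|>1$ on $E$ for some $m$. This covers self-conformal sets with the strong separation condition, hyperbolic Julia sets, and all closed invariant sets of analytic expanding circle maps. Limit sets of convex cocompact Kleinian groups are magnifiable as well. Our main result is the following dichotomy.

\begin{theorem}\label{thm:main1}
    Let $\Psi$ be a nonlinear conformal IFS on $\Omega$, let $K$ be an invariant set, and let $E$ be magnifiable. Then exactly one of the following holds.
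    \begin{enumerate}
        \item For every $c>0$, there are only finitely many univalent maps $h\colon\Omega\to\C$ with $h(K)\subset E$ and $\diam h(K)\geq c$.
        \item $E$ contains a \emph{swept copy} of $K$: there are univalent maps $\chi$ on $\Omega$ and $G$ on $\chi(\Omega)+[0,1]$ such that $G(\chi(K)+[0,1])\subset E$.
    \end{enumerate}
    In particular, \textup{(1)} holds whenever $E$ contains no analytic arc.
\end{theorem}

On the real line, the last hypothesis just says that $E$ has empty interior. Nonlinearity cannot be dropped. If $F$ and $E$ consist of the numbers in $[0,1]$ with decimal digits in $\{0,1\}$ and in $\{0,1,2\}$ respectively, then $F+\theta\subset E$ for every $\theta\in F$, although $E$ is totally disconnected.

Theorem~\ref{thm:main1} also determines the embeddings that are merely smooth. We call $h\colon F\to\C$ a \emph{$C^1$ embedding} if $\frac{h(x)-h(y)}{x-y}$ extends to a continuous nowhere vanishing function on $F\times F$, and we write $h'$ for its values on the diagonal. When $F\subset\R$, the restriction of any $C^1$ diffeomorphism of $\R$ is an example.

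\begin{theorem}\label{thm:main2}
    Let $F$ be the attractor of a nonlinear conformal IFS $\Psi$ on $\Omega$, let $E$ be a magnifiable set containing no swept copy of $F$, and let $h\colon F\to E$ be a $C^1$ embedding.
    \begin{enumerate}
        \item For every sufficiently long word $u$, the map $h\psi_u$ extends from $F$ to a univalent map on $\Omega$.
        \item Suppose that $T$ is an expanding map of $E$. If $p$ is the fixed point of some $\psi_u$, then $h(p)$ is preperiodic under $T$, and the multiplier $\lambda$ of its cycle satisfies $\lambda^a\psi_u'(p)^b=1$ for some integers $a,b\geq1$.
    \end{enumerate}
\end{theorem}

For Cantor sets we obtain the nonlinear forms of the statements recalled at the beginning.

\begin{corollary}\label{cor:cantor}
    Let $F$ and $E$ be the attractors of conformal IFSs $\Psi$ and $\Phi$ satisfying the strong separation condition, with $\Psi$ nonlinear.
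    \begin{enumerate}
        \item If there is a $C^1$ embedding $F\to E$, then every multiplier of $\Psi$ has a power which is a multiplier of $\Phi$.
        \item If there is none, then there is $c>0$ such that $\dimh(h(F)\cap E)\leq\dimh F-c$ for every $C^1$ embedding $h\colon F\to\C$.
        \item If a $C^1$ embedding $f\colon F\to F$ has a fixed point $p$ with $|f'(p)|<1$, then some power of $f'(p)$ is a multiplier of $\Psi$.
    \end{enumerate}
\end{corollary}

In concrete cases the embeddings can be identified. For a finite set $A\subset\N$, let $F_A$ be the set of numbers in $(0,1)$ whose partial quotients all belong to $A$.

\begin{corollary}\label{cor:cf}
    Let $A,B\subset\N$ be finite sets with at least two elements. Every $C^1$ embedding $F_A\to F_B$ agrees, near each point of $F_A$, with an element of $\mathrm{PGL}_2(\Q)$.
\end{corollary}

\begin{corollary}\label{cor:julia}
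    Let $f,g$ be rational maps of degree at least $2$. Suppose that $g$ is hyperbolic and that $J(g)$ contains no analytic arc. If a non-empty relatively open subset of $J(f)$ is contained in $J(g)$, then $J(f)=J(g)$, and $g^a\circ f^l=g^b$ for some $l\geq1$ and $b>a$.
\end{corollary}

Let us describe the idea behind Theorem~\ref{thm:main1}. Restricting an embedding to the piece $\psi_u(K)$ and magnifying gives a new embedding $h_u$. Suppose that two words $x,y$ of equal length lead to nearly the same embedding. If we replace $x$ by $y$ in the address of a point, then its magnified image moves slightly and stays in $E$. We call such a replacement a \emph{flip}. Flips are our substitute for composition: when they are made in disjoint blocks of the address, their displacements add up. Many flips with comparable displacements therefore create a long progression in $E$, and in the limit a swept copy. So if there is no swept copy, each scale is the displacement of a bounded number of flips.

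On the other hand, there are exponentially many words and the embeddings form a compact set, so near coincidences are plentiful. The difficulty is that $h_x$ and $h_y$ may be equal, as happens for the embeddings that really exist, or so close that no useful displacement is produced. This is where nonlinearity enters. Two distinct but nearby embeddings cannot both have such a coincidence, since their difference is distorted differently by $\psi_x$ and by $\psi_y$. We deduce that every close pair of embeddings yields flips on a positive proportion of scales. Infinitely many embeddings give pairs at infinitely many degrees of closeness, and then some scale receives too many flips.

Several ingredients have a history. Renormalization of embeddings is used in~\cite{FHR14,AHW24}. Extracting a direction of invariance from two nearby orbits is the theme of the exponential drift of Benoist and Quint~\cite{BQ11}. Adding up many small displacements at one scale is the mechanism behind Hochman's inverse theorem~\cite{Hoc14} and the variance summation of Kittle and Kogler~\cite{KK24}. Condition (N2) below is a version of Dolgopyat's non-integrability condition~\cite{Dol98}. None of these theorems is invoked, and the proof of Theorem~\ref{thm:main1} needs only classical function theory. It does not apply to linear sources, nor to systems that are smooth but not analytic.

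The paper is organized as follows. Section~\ref{sec:pre} contains a normal form for the IFS, some estimates for random words, and the renormalization procedure. In Section~\ref{sec:flips} we introduce flips and bound the number of them at one scale. Theorem~\ref{thm:main1} is proved in Section~\ref{sec:main}. The remaining results are derived in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic notation}
We write $B_r=B(0,r)$ for open discs, $fg$ for the composition of maps, and $Nf=f''/f'$. Thus $N(fg)=(Nf\circ g)g'+Ng$. Koebe's theorems are used without comment. In particular, $|Nf(\zeta)|\leq4$ if $f$ is univalent on $B(\zeta,1)$, and univalent maps have uniformly bounded distortion on compact subsets of their domain. The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ involve constants depending only on $\Psi$, $K$ and $E$, unless we say otherwise.

In Definition~\ref{def:magnifiable} the radius may range over any bounded interval, since the identity serves as a magnification of large discs. If $T$ is an expanding map of $E$, then there is $\rho>0$ such that $T^n$ is univalent on $B(q,\rho/|(T^n)'(q)|)$ for all $q\in E$ and $n\geq0$; see~\cite{PU10}. As $|(T^n)'(q)|$ tends to infinity with bounded successive ratios, $E$ is then magnifiable by iterates of $T$.

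\subsection{A normal form}

\begin{lemma}\label{lem:normal}
    Let $\Psi$ be a nonlinear conformal IFS on $\Omega$. There are an affine map $A$ with $A(\overline{B_3})\subset\Omega$, two words $a_1,a_2$, and $\gamma\in\C$ with $0<|\gamma|\leq\frac14$, such that the maps $\varphi_i=A^{-1}\psi_{a_i}A$ have the following properties.
    \begin{enumerate}
        \item[\textup{(N1)}] The images of $\varphi_1$ and $\varphi_2$ have disjoint closures contained in $B_{1/4}$.
        \item[\textup{(N2)}] On $B_3$ we have $|\varphi_i'|\leq|\gamma|/100$ and $|N\varphi_1-N\varphi_2-\gamma|\leq|\gamma|/10$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Let $\chi$ be the Koenigs linearizing map of $\psi_1$. It is univalent on $\Omega$, and $N(\psi_1^k)\to N\chi$ locally uniformly. Since $\Psi$ is nonlinear, after relabelling the function $\nu=N(\chi\psi_2)-N\chi$ is not identically zero. The attractor $F$ has no isolated points, so there is $p\in F$ with $\nu(p)\neq0$. Choose $r$ so small that $\overline{B(p,3r)}\subset\Omega$, that $|\nu-\nu(p)|\leq|\nu(p)|/20$ on this disc, and that $\gamma:=r\nu(p)$ has modulus at most $\frac14$. Put $A(\zeta)=p+r\zeta$.

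    Choose words $w_1,w_2$ such that $\psi_{w_1}(\Omega)$ and $\psi_{w_2}(\Omega)$ have disjoint closures in $B(p,r/4)$. Take $a_1=w_11^k2$ and $a_2=w_21^k$. As $k\to\infty$ we have $\psi_{a_i}'\to0$ and $N\psi_{a_1}-N\psi_{a_2}\to\nu$, uniformly on $B(p,3r)$. Since $N\varphi_i=r\,(N\psi_{a_i})\circ A$, any large $k$ will do.
\end{proof}

The two alternatives in Theorem~\ref{thm:main1} exclude each other, because in case (2) the maps $G\circ(\chi+\theta)$, $\theta\in[0,1]$, are distinct embeddings of comparable size. Suppose that (1) fails. By normality, some univalent map sending $K$ into $E$ is a locally uniform limit of other such maps. The set
\[
    K'=A^{-1}(\psi_{a_1}(K)\cup\psi_{a_2}(K))\subset B_{1/4}
\]
is invariant under $\varphi_1,\varphi_2$. Embeddings of $K$ restrict to embeddings of $K'$, and distinct ones remain distinct on $B_3$. A swept copy of $K'$ with $\chi$ defined on $B_1$ gives a swept copy of $K$ on composing with $A^{-1}\psi_{a_1}$. So we may replace $(\Psi,K)$ by $(\{\varphi_1,\varphi_2\},K')$.

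\emph{Until the end of Section~\ref{sec:main} we assume the following, and seek a contradiction.} The system $\Psi=\{\psi_1,\psi_2\}$ on $B_3$ satisfies (N1) and (N2), its attractor is $F$, and $K\subset B_{1/4}$ is invariant. Some univalent map on $B_3$ sending $K$ into $E$ is a locally uniform limit of other such maps. Finally, $E$ contains no swept copy of $K$ with $\chi$ defined on $B_1$.

Write $\Sigma=\{1,2\}$. There is a constant $L$ such that for every word $u$,
\begin{equation}\label{eq:distortion}
    L^{-|u|}\leq|\psi_u'|\leq4^{-|u|}\quad\text{and}\quad|N\psi_u|\leq4\qquad\text{on }B_2.
\end{equation}
The sets $\psi_w(B_3)$, $w\in\Sigma^m$, are pairwise disjoint. Hence the sets $\psi_w(F)$, $w\in\Sigma^m$, are at mutual distance $\gtrsim L^{-m}$.

For $z\in\Sigma^\N$ we write $z|t=z_1\cdots z_t$ and $z(s,t]=z_{s+1}\cdots z_t$. Let $\xi_t\in F$ be the point with address $z_{t+1}z_{t+2}\cdots$, so that $\xi_s=\psi_{z(s,t]}(\xi_t)$. Put
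\[
    H(t)=-\log_2|\psi_{z|t}'(\xi_t)|.
\]
Then $H(0)=0$ and $2\leq H(t+1)-H(t)\leq\log_2L$. Random words and sequences always have independent, uniformly distributed letters.

\subsection{Estimates for random words}

The first two lemmas say that a small holomorphic function is nearly constant, in relative terms, on most small pieces.

\begin{lemma}\label{lem:zerofree}
    Let $d\not\equiv0$ be holomorphic on $B_1$ with $|d|<1$, and put $A=-\log\sup_{B_{1/4}}|d|$. For each $m\geq1$, the function $d\circ\psi_w$ has no zero in $B_3$ for all but at most $3A$ words $w\in\Sigma^m$. If it has none, then $D:=-\log|d(\psi_w(0))|\geq A$ and
    \[
        e^{-2D}\leq|d\circ\psi_w|\leq e^{-D/2},\qquad\Big|\frac{(d\circ\psi_w)'}{d\circ\psi_w}\Big|\leq2D\qquad\text{on }B_1.
    \]
\end{lemma}
\begin{proof}
    Apply Jensen's formula on the disc of radius $\frac34$ centred at a maximum point of $|d|$ in $\overline{B_{1/4}}$. It shows that $d$ has at most $A/\log\frac32\leq3A$ zeros in $B_{1/4}$, and the sets $\psi_w(B_3)\subset B_{1/4}$ are disjoint. The estimates are Harnack's inequalities for the positive harmonic function $-\log|d\circ\psi_w|$ on $B_3$ and for its gradient.
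\end{proof}

\begin{lemma}\label{lem:stable}
    The following holds for all large $n$. Let $d$ be holomorphic on $B_1$ with $|d|<1$, and let $w\in\Sigma^{3n}$ be random. With probability at least $1-3\cdot2^{-3n/2}$, either
    \[
        |d|\leq\exp(-2^{n/2})\ \text{ on }\psi_w(B_1),
    \]
    or $|d(\zeta)-d(\zeta')|\leq2^{-n}|d(\zeta')|$ for all $\zeta,\zeta'\in\psi_w(B_1)$.
\end{lemma}
\begin{proof}
    We may assume that $d\not\equiv0$ and $A<2^{n/2}$, since otherwise the first alternative always holds. With the stated probability, Lemma~\ref{lem:zerofree} gives no zero for the word formed by the first $2n$ letters of $w$. If the corresponding $D$ is at least $2\cdot2^{n/2}$, the first alternative holds. If not, the logarithmic derivative of $d\circ\psi_w$ is at most $4\cdot2^{n/2}\cdot4^{-n}$ on $B_1$, which gives the second.
\end{proof}

The next lemma is the only place where (N2) is essential. It says that different words pull back a vector field differently.

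\begin{lemma}\label{lem:separation}
    The following holds for all large $n$. Let $v$ be holomorphic without zeros on $B_1$, with $|v'/v|\leq5$, and put $v_u=(v\circ\psi_u)/\psi_u'$ for every word $u$. If $x,y\in\Sigma^n$ are distinct and $\xi\in F$ has a random address, then
    \[
        \Big|\frac{v_y(\xi)}{v_x(\xi)}-1\Big|>L^{-4n}
    \]
    with probability at least $1-4^{-n}$.
\end{lemma}
\begin{proof}
    We have $v_{uu'}=(v_u\circ\psi_{u'})/\psi_{u'}'$, and $|v_u'/v_u|\leq5$ on $B_1$ for all $u$ by \eqref{eq:distortion} and (N2). Write $x=x'is$ and $y=y'js$, where $i\neq j$ are letters and $s$ is the longest common suffix. Then $v_y/v_x=\rho\circ\psi_s$ with $\rho=v_{y'j}/v_{x'i}$, and
    \[
        \frac{\rho'}{\rho}=N\psi_i-N\psi_j+\Big(\frac{v_{y'}'}{v_{y'}}\circ\psi_j\Big)\psi_j'-\Big(\frac{v_{x'}'}{v_{x'}}\circ\psi_i\Big)\psi_i'.
    \]
    By (N2), this stays within $|\gamma|/5$ of one of the constants $\pm\gamma$. So a branch of $\log\rho$ satisfies
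    \[
        \tfrac12|\gamma||\zeta-\zeta'|\leq|\log\rho(\zeta)-\log\rho(\zeta')|\leq1\qquad(\zeta,\zeta'\in B_1),
    \]
    and therefore $|\rho(\zeta)/\rho(\zeta')-1|\gtrsim|\zeta-\zeta'|$. It follows that the set of $\xi\in F$ violating the conclusion has diameter $\lesssim L^{-3n}$. For large $n$ it meets at most one of the sets $\psi_w(F)$, $w\in\Sigma^{2n}$.
\end{proof}

We also need a form of Kraft's inequality. The \emph{scale} of a number $r>0$ is the integer $\ell$ with $2^{-\ell-1}<r\leq2^{-\ell}$.

\begin{lemma}\label{lem:kraft}
    There is an absolute constant $Q>1$ with the following property. Let $P\subset\C^2$ be finite, and for $a\in P$ let $\nu_P(a)$ be the number of distinct scales of the distances from $a$ to the other points of $P$, in the maximum norm. Then for every $m$, at most $Q^m$ points $a\in P$ have $\nu_P(a)\leq m$.
\end{lemma}
\begin{proof}
    We show $\sum_{a\in P}Q^{-\nu_P(a)}\leq1$ by induction on $\#P$, the case of one point being clear. Partition $P$ into at most $Q$ sets $P_i$ of diameter at most $\frac18\diam P$. Every $a\in P_i$ is at distance at least $\frac12\diam P$ from some point of $P$. So $\nu_P(a)\geq\nu_{P_i}(a)+1$, and the induction hypothesis finishes the proof.
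\end{proof}

\subsection{Renormalization}

Let $f$ be univalent on $B_3$ with $f(K)\subset E$. Take $q\in f(K)$ and $r=2\diam f(B_{1/2})\asymp|f'(0)|\lesssim1$, and let $T$ be a magnification of $B(q,r)$. For $i=1,2$ the map $f_i=Tf\psi_i$ is univalent on $B_3$, and
\begin{equation}\label{eq:successor}
    f(\psi_i(\zeta))\in E\ \Longrightarrow\ f_i(\zeta)\in E\qquad(\zeta\in B_3).
\end{equation}
In particular $f_i(K)\subset E$. Moreover, $|f_i'(0)|\geq a_0$ for a constant $a_0>0$ independent of $f$. We call $f_1,f_2$ \emph{successors} of $f$. They belong to the set
\[
    \E=\{h\text{ univalent on }B_3:\ h(K)\subset E,\ |h'(0)|\geq a_0\},
\]
which is compact for locally uniform convergence. Fix $C_0$ such that $2/C_0\leq|h'|\leq C_0/2$ on $B_2$ for all $h\in\E$.

A \emph{neighbour} of $f$ is a holomorphic map $k\neq\id$ from $B_1$ to $B_2$ with $fk(K)\subset E$. We call $f$ \emph{movable} if it has neighbours converging uniformly to the identity, and we let $\M$ be the set of movable elements of $\E$.

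\begin{lemma}\label{lem:movable}
    The set $\M$ is non-empty and compact, and it contains the successors of its elements. For every $A_0>0$ there is $A_1$ such that each $h\in\M$ has a neighbour $k$ with
    \begin{equation}\label{eq:neighbour}
        \sup_{B_1}|k-\id|<e^{-A_0}\quad\text{and}\quad\sup_{B_{1/4}}|k-\id|>e^{-A_1}.
    \end{equation}
\end{lemma}
\begin{proof}
    If univalent maps $f^{(n)}\neq f$ send $K$ into $E$ and converge to a univalent map $f$, then the maps $f^{-1}f^{(n)}$ show that $f$ is movable. Hence $\M$ is closed, and by our standing assumption some movable map exists. If $k$ is a neighbour of $f$ close to the identity, then $\psi_i^{-1}k\psi_i$ is a neighbour of $f_i$, by \eqref{eq:successor} and the identity theorem. So successors of movable maps lie in $\M$.

    If $k$ is a neighbour of $h$ satisfying \eqref{eq:neighbour} and $\widetilde h\in\E$ is close enough to $h$, then $\widetilde h^{-1}hk$ is a neighbour of $\widetilde h$ satisfying \eqref{eq:neighbour}. For fixed $A_0$, the sets of $h\in\M$ having such a neighbour are therefore open. They increase with $A_1$ and cover $\M$, so one of them equals $\M$.
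\end{proof}

\begin{definition}
    A \emph{tree} is a family $(g_u)$ of univalent maps on $B_1$, indexed by the words that extend a fixed word and have length in a fixed interval, such that $g_u(K)\subset E$, $C_0^{-1}\leq|g_u'|\leq C_0$, and
    \begin{equation}\label{eq:tree}
        g_u(\psi_{u'}(\zeta))\in E\ \Longrightarrow\ g_{uu'}(\zeta)\in E\qquad(\zeta\in B_1).
    \end{equation}
\end{definition}

Starting from any $h_\varnothing\in\M$, and letting $h_{u1},h_{u2}$ be successors of $h_u$, we obtain a tree $(h_u)$ indexed by all words and consisting of elements of $\M$. We call it a \emph{movable tree}. For any word $u_0$, the family $(h_{u_0u})_u$ is again a movable tree.

\section{Flips and progressions}\label{sec:flips}

\begin{definition}\label{def:flip}
    Let $(g_u)$ be a tree, $z\in\Sigma^\N$ and $\eta>0$. Let $s<t$, put $x=z(s,t]$, and let $y$ be a word of length $t-s$. The triple $(s,t,y)$ is an \emph{$\eta$-flip} along $z$ if
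    \begin{equation}\label{eq:close}
        |\psi_y-\psi_x|\leq\eta\quad\text{and}\quad|\psi_y'/\psi_x'-1|\leq\eta\qquad\text{on }B_1,
    \end{equation}
    and if its \emph{error} $d=g_{(z|s)y}-g_{z|t}$ satisfies $|d|\leq\eta$ on $B_1$ and $d(\xi_t)\neq0$.
    \begin{enumerate}
        \item The \emph{size} of the flip is the complex number
        \[
            \sigma=\frac{d(\xi_t)\,\psi_{z|t}'(\xi_t)}{g_{z|t}'(\xi_t)},
        \]
        and its \emph{height} is the scale of $|\sigma|$. Note that $|\sigma|\asymp|d(\xi_t)|2^{-H(t)}$.
        \item The flip is \emph{settled at time} $s'\geq t$ if $|d-d(\xi_t)|\leq\eta|d(\xi_t)|$ on $\psi_{z(t,s']}(K)$.
        \item Flips $(s_j,t_j,y_j)$, $1\leq j\leq M$, form a \emph{chain} if for each $j<M$ we have $t_j\leq s_{j+1}$ and the $j$-th flip is settled at time $s_{j+1}$.
    \end{enumerate}
\end{definition}

The size is the displacement caused by the flip, expressed in the coordinate of time $0$. A flip which is settled at some time remains so at later times. Hence a subfamily of a chain is a chain.

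\begin{proposition}\label{prop:crowding}
    There are $\eta>0$ and $M_0\in\N$ such that no tree has a chain of $M_0$ $\eta$-flips of the same height along any sequence.
\end{proposition}
\begin{proof}
    Suppose not, and fix a large integer $M$. By the pigeonhole principle, for arbitrarily small $\eta$ there is a tree $(g_u)$ with a chain of $\eta$-flips $(s_j,t_j,y_j)$, $1\leq j\leq M$, along some $z$, whose sizes satisfy $|\sigma_j/\sigma_M-1|\leq M^{-2}$. Below, $o(1)$ refers to $\eta\to0$ with $M$ fixed, and is uniform in all other data. Write
    \[
        g_j=g_{z|t_j},\qquad g_j^*=g_{(z|s_j)y_j},\qquad d_j=g_j^*-g_j,\qquad t_0=s_1,\qquad g_0=g_{z|t_0}.
    \]
    Put $t=t_M$ and $\beta=\sigma_M/\psi_{z|t}'(\xi_t)$. Then $|\beta|\asymp|d_M(\xi_t)|=o(1)$. Choose a word $w=z(t,t']$ with $|\psi_w'(0)|\asymp M|\beta|$.

    \smallskip\noindent\textbf{Step 1: composing the flips.}
    The map $\lambda_j=(g_j^*)^{-1}g_j$ is defined and univalent on $B_{3/4}$, where it equals $\id+O(\eta)$. So $\lambda_j'=1+O(\eta)$ on $B_{1/2}$. Define univalent maps $\Theta_j\colon B_{1/2}\to B_{1/2}$ by
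    \[
        \Theta_M=\id,\qquad\Theta_{j-1}=\psi_{z(t_{j-1},s_j]}\,\psi_{y_j}\,\lambda_j\,\Theta_j .
    \]
    If $g_{j-1}(\Theta_{j-1}(\zeta))\in E$, then \eqref{eq:tree} gives $g_j^*(\lambda_j\Theta_j(\zeta))\in E$, that is, $g_j(\Theta_j(\zeta))\in E$. Since $g_j(K)\subset E$, we obtain
    \begin{equation}\label{eq:lands}
        \Theta_j(\zeta)\in K\ \Longrightarrow\ g_M(\zeta)\in E\qquad(0\leq j\leq M).
    \end{equation}
    Let $P_j=\psi_{z(t_j,t]}$, so that $P_{j-1}=\psi_{z(t_{j-1},s_j]}\psi_{z(s_j,t_j]}P_j$. By \eqref{eq:close}, \eqref{eq:distortion} and downward induction on $j$,
    \begin{equation}\label{eq:theta}
        \Theta_j=P_j+o(1)\quad\text{and}\quad\Theta_j'=(1+o(1))P_j'\qquad\text{on }B_{1/2}.
    \end{equation}

    \smallskip\noindent\textbf{Step 2: a progression through each point of $\psi_w(K)$.}
    Fix $\omega\in\psi_w(K)$, and define points of $K$ by
    \[
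        \omega_M=\omega,\qquad\omega_{j-1}=\psi_{z(t_{j-1},s_j]}\psi_{y_j}(\omega_j).
    \]
    We claim that there are points $\zeta_M=\omega,\zeta_{M-1},\dots,\zeta_0$ with $\Theta_j(\zeta_j)=\omega_j$ and
    \begin{equation}\label{eq:step}
        \zeta_{j-1}-\zeta_j=(1+o(1))\frac{\sigma_j}{\psi_{z|t}'(\xi_t)}.
    \end{equation}
    Suppose that $\zeta_M,\dots,\zeta_j$ have been found. Then $|\zeta_j-\xi_t|\lesssim M|\beta|=o(1)$. As $P_j(\xi_t)=\xi_{t_j}$, \eqref{eq:theta} gives
    \[
        \omega_j=\xi_{t_j}+o(1),\qquad\Theta_j'(\zeta_j)=(1+o(1))P_j'(\xi_t).
    \]
    We also have $d_j(\omega_j)=(1+o(1))d_j(\xi_{t_j})$. For $j<M$ this holds because $\omega_j\in\psi_{z(t_j,s_{j+1}]}(K)$ and the flip is settled at time $s_{j+1}$. For $j=M$ it holds because $|d_M'|\lesssim\eta$ on $B_{1/4}$ and $|\omega-\xi_t|\lesssim M|d_M(\xi_t)|$.

    The equation $\Theta_{j-1}(\zeta)=\omega_{j-1}$ is equivalent to $\Theta_j(\zeta)=\lambda_j^{-1}(\omega_j)$. Since $g_j(\lambda_j^{-1}(\omega_j))=g_j(\omega_j)+d_j(\omega_j)$, we get
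    \[
        \frac{\lambda_j^{-1}(\omega_j)-\omega_j}{\Theta_j'(\zeta_j)}=(1+o(1))\frac{d_j(\xi_{t_j})}{g_j'(\xi_{t_j})P_j'(\xi_t)}=(1+o(1))\frac{\sigma_j}{\psi_{z|t}'(\xi_t)}.
    \]
    This quantity is $o(1)$, and $\Theta_j$ is univalent on $B(\zeta_j,\frac18)$. So by Koebe's theorems the equation has a solution $\zeta_{j-1}$ satisfying \eqref{eq:step}, which proves the claim.

    Now fix $\eta$ so small that the $o(1)$ in \eqref{eq:step} is at most $M^{-2}$ and that $M|\beta|\leq M^{-1}$. Then $|\zeta_{M-j}-\omega-j\beta|\leq|\beta|$ for $0\leq j\leq M$, and $g_M(\zeta_{M-j})\in E$ by \eqref{eq:lands}.

    \smallskip\noindent\textbf{Step 3: passing to the limit.}
    The map $\chi_M=(\psi_w-\xi_t)/(M\beta)$ is univalent on $B_3$ with $|\chi_M'(0)|\asymp1$. There is a constant $R$, independent of $M$, with $|\chi_M|\leq R-3$ on $B_2$. Let $T$ be a magnification of $B(g_M(\xi_t),C_0RM|\beta|)$, and put
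    \[
        G_M(\zeta)=T\big(g_M(\xi_t+M\beta\zeta)\big),\qquad\zeta\in B_R.
    \]
    Then $G_M$ is univalent, $G_M(0)\in E$ and $|G_M'(0)|\asymp1$. By Step 2, every point of $\chi_M(K)+[0,1]$ lies within $2/M$ of $G_M^{-1}(E)$. Let $M\to\infty$ along a subsequence on which $\chi_M$ and $G_M$ converge. The limits are univalent and give a swept copy of $K$ in $E$, contrary to our standing assumption.
\end{proof}

From now on $\eta$ and $M_0$ are fixed as in Proposition~\ref{prop:crowding}, and \emph{flip} means $\eta$-flip. The proposition remains true when $\eta$ is decreased, so we may assume $\eta\leq\frac1{20}$.

\section{Proof of Theorem~\ref{thm:main1}}\label{sec:main}

\subsection{Neighbours produce flips}

The next proposition says that flips with arbitrarily small error occur on a positive proportion of heights. The essential point is that the proportion does not depend on the bound for the error.

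\begin{proposition}\label{prop:production}
    There is $c>0$ with the following property. For every $0<\eps\leq\eta$ there is $\Lambda$ such that, for every movable tree $(h_u)$ and random $z\in\Sigma^\N$, one can find a stopping time $1\leq\tau\leq\Lambda$ with
    \[
        \EE R\geq c\,\EE\tau.
    \]
    Here $R$ is the number of integers in $[1,H(\tau)-1]$ which are heights of flips of $(h_u)$ along $z$ whose error is at most $\eps$ on $B_1$.
\end{proposition}
\begin{proof}
    Let $A_0$ be large in terms of $\eps$. Implicit constants below do not depend on $\eps$. Take a neighbour $k=\id+f$ of $h_\varnothing$ as in Lemma~\ref{lem:movable}, so that $A:=-\log\sup_{B_{1/4}}|f|$ lies in $[A_0,A_1]$.

    \smallskip\noindent\textbf{Step 1: the stopping time.}
    Put $m=\lceil\log_2(6A)\rceil$ and $w=z|m$. Call $w$ \emph{good} if $f\circ\psi_w$ has no zero in $B_3$. By Lemma~\ref{lem:zerofree}, this has probability at least $\frac12$. For good $w$ put $\Delta=-\log|f(\psi_w(0))|\geq A$. Define
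    \[
        \tau=m+\lceil2\Delta\rceil\ \text{ if $w$ is good},\qquad\tau=m\ \text{ otherwise}.
    \]
    The holomorphic functions on $B_1$ with $|f|\leq1$ and $\sup_{B_{1/4}}|f|\geq e^{-A_1}$ form a compact family not containing $0$, and $m$ is bounded in terms of $A_1$. So $\sup_{B_1}|f\circ\psi_w|$ is bounded below in terms of $A_1$. This supremum is at most $e^{-\Delta/2}$ for good $w$. Hence $\tau\leq\Lambda$, where $\Lambda$ depends on $\eps$ but not on the tree.

    Since $m\leq A\leq2\,\EE(\Delta;\,w\text{ good})$, we have $\EE\tau\leq5\,\EE(\Delta;\,w\text{ good})$. It is therefore enough to fix a good $w$ and prove that
    \begin{equation}\label{eq:goal}
        \EE(R\mid z|m=w)\gtrsim\Delta.
    \end{equation}

    \smallskip\noindent\textbf{Step 2: a second tree.}
    Let $m_*=\lfloor\Delta/(4\log L)\rfloor$, and consider the words $u$ extending $w$ with $m<|u|\leq m_*$. Put $v_u=(f\circ\psi_u)/\psi_u'$. By Lemma~\ref{lem:zerofree} and \eqref{eq:distortion},
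    \[
        e^{-2\Delta}\leq|v_u|\leq e^{-\Delta/4}\qquad\text{on }B_2.
    \]
    So $k_u:=\psi_u^{-1}k\psi_u$ is defined on $B_2$, and
    \begin{equation}\label{eq:ku}
        k_u=\id+\big(1+O(e^{-\Delta/4})\big)v_u .
    \end{equation}
    The maps $g_u=h_uk_u$, restricted to $B_1$, form a tree. Indeed, $k_u$ is $C^1$-close to the identity on $B_1$, which gives univalence and the derivative bounds. The inclusion $g_u(K)\subset E$ and property \eqref{eq:tree} follow from \eqref{eq:successor}, since $k\psi_u=\psi_uk_u$ and $k_u\psi_{u'}=\psi_{u'}k_{uu'}$.

    Put $n=\lfloor\sqrt\Delta\rfloor$, $s_b=m+4nb$ and $t_b=s_b+n$. We use the blocks $(s_b,t_b]$ for $1\leq b\leq b_*$, where $b_*$ is the largest integer with $s_{b_*+1}\leq m_*$. Note that $b_*n\asymp\Delta$. If $|u|\geq s_1$, then Lemma~\ref{lem:zerofree} and \eqref{eq:distortion} give
    \begin{equation}\label{eq:logder}
        |v_u'/v_u|\leq2\Delta\cdot4^{-4n}+4\leq5\qquad\text{on }B_1.
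    \end{equation}

    \smallskip\noindent\textbf{Step 3: the two trees cannot both have a deep coincidence.}
    Fix $b$ and condition on $u=z|s_b$. In Steps 3 and 4 we abbreviate $h_{uy},g_{uy},k_{uy},v_{uy}$ to $h_y,g_y,k_y,v_y$ for $y\in\Sigma^n$. The word $x=z(s_b,t_b]$ and the point $\xi=\xi_{t_b}$ are random and independent.

    Partition $\Sigma^n$ into classes so that any two words in one class satisfy \eqref{eq:close}, and the corresponding maps $h_y$ differ by at most $\eps/2$ on $B_2$. The functions $\psi_y$, $\psi_y'/\psi_y'(0)$ and $h_y$ range over precompact families on $B_2$, while $\log|\psi_y'(0)|$ ranges over an interval of length $O(n)$. So this can be done with at most $C_\eps n$ classes, where $C_\eps$ depends on $\eps$ but not on $n$. For $y\neq x$ in the class of $x$, put
    \[
        d_y=h_y-h_x,\qquad\widetilde d_y=g_y-g_x,\qquad\mu_y=\max\{|d_y(\xi)|,|\widetilde d_y(\xi)|\}.
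    \]
    By \eqref{eq:ku}, both $d_y$ and $\widetilde d_y$ are at most $\eps$ on $B_1$.

    Let $w'=z(t_b,s_{b+1}]$, a word of length $3n$. Let $\mathcal G$ be the event that, for every such $y$,
    \begin{enumerate}[(a)]
        \item $|v_y(\xi)/v_x(\xi)-1|>L^{-4n}$;
        \item the conclusion of Lemma~\ref{lem:stable} holds on $\psi_{w'}(B_1)$ for both $d_y$ and $\widetilde d_y$.
    \end{enumerate}
    By Lemmas~\ref{lem:stable} and~\ref{lem:separation} and by \eqref{eq:logder}, the event $\mathcal G$ fails with probability at most $2^n(4^{-n}+6\cdot2^{-3n/2})\leq\frac14$.

    Suppose that $\mathcal G$ occurs, and put $\delta=|v_x(\xi)|$. By \eqref{eq:close} and \eqref{eq:logder}, $|v_y(\xi)|\leq2\delta$. Since $e^{-\Delta/4}$ is much smaller than $L^{-4n}$, (a) and \eqref{eq:ku} give
    \[
        \delta L^{-4n}\lesssim|k_y(\xi)-k_x(\xi)|\lesssim\delta .
    \]
    Now write
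    \[
        \widetilde d_y(\xi)=d_y(k_y(\xi))+\big[h_x(k_y(\xi))-h_x(k_x(\xi))\big].
    \]
    The bracket has modulus comparable to $|k_y(\xi)-k_x(\xi)|$. The set $\psi_{w'}(B_1)$ contains a disc about $\xi$ of radius $\gtrsim L^{-3n}$, so it contains $k_y(\xi)$. Thus by (b),
    \[
        |d_y(k_y(\xi))|\leq2|d_y(\xi)|+\exp(-2^{n/2}).
    \]
    The last term is negligible compared with $\delta L^{-4n}\geq e^{-2\Delta}L^{-4n}$. We conclude that
    \begin{equation}\label{eq:mu}
        \delta L^{-4n}\lesssim\mu_y\lesssim|d_y(\xi)|+\delta .
    \end{equation}

    \smallskip\noindent\textbf{Step 4: the flips of one block.}
    By \eqref{eq:mu}, there is a constant $C_1$ such that $|d_y(\xi)|\asymp\mu_y$ whenever $\mu_y\geq C_1\delta$. Assign $y$ to the tree $(h_u)$ if $\mu_y\geq C_1\delta$ or $\mu_y=|d_y(\xi)|$, and to the tree $(g_u)$ otherwise. In the assigned tree, $(s_b,t_b,y)$ is a flip whose error at $\xi$ has modulus $\asymp\mu_y$. This is much larger than $\exp(-2^{n/2})$. So the second alternative of Lemma~\ref{lem:stable} holds, and the flip is settled at time $s_{b+1}$.

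    The size of this flip has modulus $\asymp\mu_y2^{-H(t_b)}$. By the definition of $v_x$,
    \[
        \delta\,2^{-H(t_b)}=|f(\xi_0)|\geq e^{-2\Delta},
    \]
    and this number does not depend on $b$. Together with \eqref{eq:mu}, this has two consequences. First, all the heights lie in $[1,3\Delta]$, which is contained in $[1,H(\tau)-1]$ because $H(\tau)\geq4\Delta$. Second,
    \begin{equation}\label{eq:window}
        \text{the heights of the flips assigned to $(g_u)$ are within $O(n)$ of }-\log_2|f(\xi_0)|.
    \end{equation}

    To count the heights, fix $\xi$ and apply Lemma~\ref{lem:kraft} in each class to the points $a_y=(h_y(\xi),g_y(\xi))$. The distance from $a_x$ to $a_y$ is $\mu_y$, and it is non-zero on $\mathcal G$. Choose $c_1>0$ with $Q^{c_1}=\sqrt2$. Then the probability that $\mathcal G$ occurs and the numbers $\mu_y$ have at most $c_1n$ distinct scales is at most $C_\eps n\,2^{n/2}2^{-n}\leq\frac14$. Hence, with probability at least $\frac12$, the flips constructed in block $b$ have $\gtrsim n$ distinct heights.

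    \smallskip\noindent\textbf{Step 5: summing over the blocks.}
    Let $Y$ be the number of pairs $(b,\ell)$ such that a flip of height $\ell$ was constructed in block $b$. By Step 4, $\EE(Y\mid z|m=w)\gtrsim b_*n\asymp\Delta$. Flips of the same tree constructed in different blocks form a chain. So by Proposition~\ref{prop:crowding}, in each of the two trees a given height occurs for fewer than $M_0$ blocks. In view of \eqref{eq:window},
    \[
        Y\leq M_0R+O(M_0n).
    \]
    Since $n\leq\sqrt\Delta$ and $\Delta$ is large, \eqref{eq:goal} follows.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
    Fix a movable tree $(h_u)$ and a large integer $J$. Choose $\eta\geq\eps_1>\eps_2>\dots>\eps_J$ successively. Let $\Lambda_1\leq\dots\leq\Lambda_J$ be corresponding bounds from Proposition~\ref{prop:production}, and take each $\eps_{j+1}$ so small that
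    \begin{equation}\label{eq:hierarchy}
        L^{\Lambda_j}\eps_{j+1}\leq c_2\eta,
    \end{equation}
    where $c_2$ is a small constant.

    Fix $j$, and let $z$ be random. Define stopping times $0=i_0<i_1<\cdots$ by letting $i_{r+1}-i_r$ be the stopping time given by Proposition~\ref{prop:production} for $\eps_j$, the tree $(h_{(z|i_r)u})_u$ and the sequence $z_{i_r+1}z_{i_r+2}\cdots$. A flip of this subtree is a flip of $(h_u)$, and its size is multiplied by the common factor $\psi_{z|i_r}'(\xi_{i_r})$, of modulus $2^{-H(i_r)}$. So if $R_r$ heights are counted for the subtree, we obtain flips of $(h_u)$ with at least $R_r/2$ distinct heights in the open interval $(H(i_r),H(i_{r+1}))$. We call them flips of \emph{generation} $j$. Such a flip $(s,t,y)$ has error at most $\eps_j$. Since $s\geq i_r$, its height $\ell$ satisfies
    \begin{equation}\label{eq:generation}
        2^{-H(s)}\leq L^{\Lambda_j}2^{-\ell}.
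    \end{equation}

    Let $\mathcal H_j(z)$ be the set of heights obtained from the indices $r$ with $i_r<\Lambda_J$. The event $i_r<\Lambda_J$ is determined at time $i_r$. Hence
    \[
        \EE\,\#\mathcal H_j\geq\frac c2\,\EE\sum_{r:\,i_r<\Lambda_J}(i_{r+1}-i_r)\geq\frac c2\Lambda_J .
    \]
    All the sets $\mathcal H_j(z)$ are contained in $(0,2\Lambda_J\log_2L)$. So there are a sequence $z$ and an integer $\ell$ which belongs to at least $cJ/(4\log_2L)$ of the sets $\mathcal H_j(z)$. We take $J$ so large that this number exceeds $M_0$, and choose one flip of height $\ell$ from each of these generations.

    These flips form a chain when listed in decreasing order of generation. To see this, let $(s,t,y)$ have generation $j$ and error $d$, and let $(s',t',y')$ have generation $j'<j$. By \eqref{eq:generation},
    \[
        2^{H(t)-H(s')}\leq L^{\Lambda_{j'}}2^{H(t)-\ell}\lesssim L^{\Lambda_{j'}}|d(\xi_t)|.
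    \]
    As $|d(\xi_t)|\leq\eps_j$, it follows from \eqref{eq:hierarchy} that $H(s')>H(t)$, and so $s'>t$. Moreover,
    \[
        \diam\psi_{z(t,s']}(K)\asymp2^{H(t)-H(s')}\lesssim L^{\Lambda_{j'}}|d(\xi_t)|,
    \]
    and $|d'|\lesssim\eps_j$ on $B_{1/4}$. So $d$ varies by $\lesssim L^{\Lambda_{j'}}\eps_j|d(\xi_t)|$ on $\psi_{z(t,s']}(K)$. By \eqref{eq:hierarchy} again, the first flip is settled at time $s'$.

    We have found a chain of more than $M_0$ flips of the same height, which contradicts Proposition~\ref{prop:crowding}. So the standing assumptions of Section~\ref{sec:pre} are inconsistent, and the dichotomy is proved. The last assertion holds because a swept copy contains analytic arcs.
\end{proof}

\begin{remark}
    A swept copy can also be ruled out when $E$ does contain arcs. Suppose that $E$ has empty interior, and that $K$ contains a nondegenerate continuum but no analytic arc. Given $\chi$, take a small nondegenerate continuum $X\subset K$. Then $\chi(X)$ is not horizontal, so $\chi(X)+[0,1]$ contains a rectangle. Hence alternative (1) holds.
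\end{remark}

\section{Smooth embeddings and applications}\label{sec:app}

We return to a general nonlinear IFS $\Psi$ on $\Omega$. For a non-empty word $u$ put $r_u=\diam\psi_u(\Omega)$. By bounded distortion, $r_u\asymp\diam\psi_u(F)$ and $r_{uv}\asymp r_ur_v$.

\subsection{Proof of Theorem~\ref{thm:main2}}

\begin{proof}[Proof of Theorem~\ref{thm:main2}\textup{(1)}]
    Here constants may depend on $h$, and $o(1)$ refers to $|u|\to\infty$. Pick $p_u\in\psi_u(F)$, and put
    \[
        A_u(\zeta)=h(p_u)+h'(p_u)(\zeta-p_u),\qquad D_u=B\big(h(p_u),4|h'(p_u)|r_u\big).
    \]
    Then $|h-A_u|=o(1)r_u$ on $\psi_u(F)$. Call $T$ \emph{$c$-admissible} for $u$ if it is univalent on $D_u$, maps $E\cap D_u$ into $E$, and satisfies $c\leq r_u|T'(h(p_u))|\leq c^{-1}$.

    For fixed $c$ and $c$-admissible $T$, the maps $TA_u\psi_u$ lie in a compact family of univalent maps on $\Omega$. On $F$ they differ by $o(1)$ from the maps $Th\psi_u$, which take values in $E$. So all their limits as $|u|\to\infty$ send $F$ into $E$, with diameter bounded below. By Theorem~\ref{thm:main1}, these limits form a finite set. Thus there is a finite set $\mathcal F_c$ of univalent maps sending $F$ into $E$ such that
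    \begin{equation}\label{eq:near}
        \text{$Th\psi_u$ is uniformly $o(1)$-close on $F$ to an element of $\mathcal F_c$.}
    \end{equation}

    For long $u$, let $T_u$ be a magnification of $D_u$. It is $c_0$-admissible for a fixed $c_0$. Let $g_u\in\mathcal F_{c_0}$ be such that $T_uA_u\psi_u-g_u\to0$ locally uniformly on $\Omega$. Then $\eps_u:=\max_F|T_uh\psi_u-g_u|$ tends to $0$. We claim that $\eps_u=0$ for all long $u$.

    If not, fix a small $\theta>0$, and take arbitrarily long words $u$ with $\eps_u>0$. Let the maximum be attained at $\xi\in F$. Choose a word $v$ with $\xi\in\psi_v(F)$ and $r_v\asymp\eps_u/\theta$. Let $S$ be a magnification of $B(g_u(\xi),Rr_v)$, where $R$ is a constant independent of $\theta$. We take $R$ so large that the concentric disc of half the radius contains $g_u\psi_v(\Omega)$ and $T_u(D_{uv})$. This is possible since $D_{uv}$ lies in the disc concentric with $D_u$ of half the radius, $r_{uv}\asymp r_ur_v$, and $\eps_u\lesssim r_v$.

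    Then $ST_u$ is $c_1$-admissible for $uv$, and $Sg_u\psi_v$ is a univalent map sending $F$ into $E$ with diameter at least $c_1$, where $c_1>0$ does not depend on $\theta$. By Theorem~\ref{thm:main1} we may enlarge $\mathcal F_{c_1}$ to a finite set containing all maps of the latter kind. By the choice of $\xi$ and $v$,
    \[
        \max_F|ST_uh\psi_{uv}-Sg_u\psi_v|\asymp\frac{\eps_u}{r_v}\asymp\theta .
    \]
    Distinct elements of $\mathcal F_{c_1}$ differ on $F$, by the identity theorem. If $\theta$ is small compared with their mutual distances, the last display contradicts \eqref{eq:near} for the word $uv$. The claim follows.

    Let $\Omega'$ be a relatively compact subdomain of $\Omega$ containing all the sets $\psi_i(\Omega)$. For long $u$, the map $g_u$ is uniformly close to $T_uA_u\psi_u$ on $\Omega'$, so $g_u(\Omega')\subset T_u(D_u)$. Hence $T_u^{-1}g_u\psi_i$ is a univalent extension of $h\psi_{ui}$ to $\Omega$.
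\end{proof}

For the remaining statements we record a direct consequence of Theorem~\ref{thm:main1}.

\begin{lemma}\label{lem:relation}
    Let $E$ have an expanding map $T$ and contain no swept copy of $F$. Let $f_j$, $j\geq1$, be univalent maps on $\Omega$ with $f_j(F)\subset E$ and $\diam f_j(\Omega)\asymp\diam f_j(F)\to0$. Then $T^af_j=T^bf_{j'}$ on $\Omega$ for some $j<j'$ and $a<b$.
\end{lemma}
\begin{proof}
    For large $j$, magnify by an iterate $T^{n_j}$ a disc centred at a point of $f_j(F)$, of radius $2\diam f_j(\Omega)$. Then $n_j\to\infty$. The maps $T^{n_j}f_j$ are univalent, send $F$ into $E$, and have $\diam T^{n_j}f_j(F)$ bounded below. By Theorem~\ref{thm:main1}, infinitely many of them coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}\textup{(2)}]
    By part (1), $h\psi_u^k$ extends to a univalent map $\widetilde h$ on $\Omega$ for some $k$, and $\widetilde h(p)=h(p)$. Lemma~\ref{lem:relation} gives
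    \[
        T^a\widetilde h\psi_u^j=T^b\widetilde h\psi_u^{j'}\qquad\text{with }j<j',\ a<b.
    \]
    Evaluating at $p$ shows that $q=T^a(h(p))$ is fixed by $T^{b-a}$. Differentiating at $p$ gives $(T^{b-a})'(q)\,\psi_u'(p)^{j'-j}=1$.
\end{proof}

\subsection{Cantor sets}

\begin{proof}[Proof of Corollary~\ref{cor:cantor}]
    By strong separation, $E$ is totally disconnected and the inverses of the maps in $\Phi$ define an expanding map $T$ of $E$. The multipliers of its cycles are the reciprocals of multipliers of $\Phi$. So (1) follows from Theorem~\ref{thm:main2}(2).

    For (2) we adapt an argument from~\cite{FHR14}. Let $u$ be long, and suppose that there is $p_u\in\psi_u(F)$ with $h(p_u)\in E$. Define $A_u$ and $T_u$ as in the proof of Theorem~\ref{thm:main2}(1). The maps $T_uA_u\psi_u$ lie in a compact family of univalent maps which does not depend on $h$. No member of this family sends $F$ into $E$. So there are $\eps>0$ and $m$ such that each member sends some $\psi_v(F)$ with $|v|=m$ outside the $\eps$-neighbourhood of $E$. For long $u$ it follows that $h\psi_{uv}(F)\cap E=\varnothing$ for some $v$ of length $m$.

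    With $s=\dimh F$, there is a measure on $F$ giving $\psi_u(F)$ mass $\asymp r_u^s$; see~\cite{PU10}. So the sets $\psi_u(F)$ with $|u|=n$ that meet $h^{-1}(E)$ have total mass $O_h(\theta^n)$, where $\theta<1$ does not depend on $h$. Since $r_u$ decays at most exponentially in $|u|$, the sum of $r_u^{s-c}$ over these words tends to $0$ for a small fixed $c$. As $h$ is bi-Lipschitz, (2) follows.

    For (3), take $E=F$. By Theorem~\ref{thm:main2}(1) and strong separation, $f$ extends to a univalent contraction of a small disc $D$ about $p$, with $f(F\cap D)\subset F$. Choose $u$ with $p\in\psi_u(F)$ and $\overline{\psi_u(\Omega)}\subset D$. Lemma~\ref{lem:relation}, applied to the maps $f^j\psi_u$, gives $T^af^j=T^bf^{j'}$ near $p$ with $j<j'$ and $a<b$. Thus $q=T^a(p)$ is fixed by $T^{b-a}$, and $f'(p)^{j'-j}=1/(T^{b-a})'(q)$ is a multiplier of $\Psi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cf}]
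    The set $F_A$ is the attractor of the maps $\psi_a(\zeta)=1/(a+\zeta)$, $a\in A$, on $\Omega=B(1,\frac32)$. Two of these maps have no common fixed point on the sphere. The linearizing map of $\psi_a$ is a M\"obius map with pole at its repelling fixed point, so the system is nonlinear. The Gauss map $T$ is an expanding map of the totally disconnected set $F_B$, and its iterates are locally given by elements of $\mathrm{GL}_2(\Z)$.

    Let $h\colon F_A\to F_B$ be a $C^1$ embedding. For a long word $u$, let $\widetilde h$ be the univalent extension of $h\psi_u$. For each $a\in A$, Lemma~\ref{lem:relation} applied to the maps $\widetilde h\psi_a^j$ gives $l\geq1$ and $\gamma_a\in\mathrm{GL}_2(\Z)$ with
    \[
        \widetilde h\psi_a^l=\gamma_a\widetilde h .
    \]
    We may take $l$ even and independent of $a$. The Schwarzian derivative $\mathcal S$ of $\widetilde h$ then satisfies $\mathcal S=(\mathcal S\circ\psi_a^l)((\psi_a^l)')^2$. Iterating gives $\mathcal S=0$, so $\widetilde h$ is a M\"obius map.

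    Taking $l$ divisible by $4$ if necessary, we see that $\widetilde h$ conjugates the matrices of the maps $\psi_a^l$ into $\mathrm{SL}_2(\Z)$. These matrices have no common eigenvector, so they generate the algebra $M_2(\Q)$. Thus conjugation by $\widetilde h$ preserves $M_2(\Q)$, and $\widetilde h\in\mathrm{PGL}_2(\Q)$ by the Skolem--Noether theorem. Finally, $h=\widetilde h\psi_u^{-1}$ on the relatively open set $\psi_u(F_A)$.
\end{proof}

\subsection{Julia sets}

We use standard facts on Julia sets from~\cite{Mil06}. The construction of a nonlinear subsystem below follows a classical idea of Ritt~\cite{Rit22}.

\begin{proof}[Proof of Corollary~\ref{cor:julia}]
    Choose coordinates with $\infty\notin J(g)$, so that $g$ is an expanding map of $E=J(g)$. Let $U\subset\C$ be open with $\varnothing\neq J(f)\cap U\subset E$. Pick a repelling periodic point $p\in U$ of $f$ which is not on a critical orbit. Replacing $f$ by an iterate, we may assume that $p$ is fixed, with multiplier $\lambda$. Let $P$ be the Poincar\'e function, which is meromorphic on $\C$ and satisfies
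    \[
        P(0)=p,\qquad P'(0)=1,\qquad P(\lambda\zeta)=f(P(\zeta)).
    \]
    The set $Z=P^{-1}(J(f))$ is closed, and $\lambda Z=Z$. The discrete set $P^{-1}(p)$ is infinite, because the backward orbit of $p$ accumulates at $p$. By the choice of $p$, it contains no critical point of $P$. So for each $\zeta_0\in P^{-1}(p)$ there is a univalent germ $A$ at $0$ with $A(0)=\zeta_0$ and $PA=P$.

    We claim that one of these germs is not affine. Otherwise, the group of affine maps $A$ with $PA=P$ has an infinite discrete orbit. It consists of isometries, since $P$ is not constant. If it contained no non-trivial translation, it would be abelian, would fix a point, and would have bounded orbits. So $P$ has a period $\omega\neq0$. Then $Z\supset\lambda^{-n}\omega\Z$ for all $n$, and hence $Z$ contains a line through $0$. Thus $J(f)\cap U$ contains an analytic arc, contrary to the hypothesis on $J(g)$.

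    Fix a germ $A$ that is not affine; then $A(0)\neq0$. Let $\Omega$ be a disc about $0$ so small that $A$ and $P$ are univalent near $\overline\Omega$ and $P(\Omega)\subset U$. For large $m$, the maps $\psi_1(\zeta)=\lambda^{-1}\zeta$ and $\psi_2=\lambda^{-m}A$ form a conformal IFS on $\Omega$. Its attractor $F$ is contained in $Z$ and is not a point. The system is nonlinear, because only affine maps linearize $\psi_1$. Since $P(F)\subset E$, Lemma~\ref{lem:relation} gives
    \[
        g^a(P(\lambda^{-j}\zeta))=g^b(P(\lambda^{-j'}\zeta))\qquad\text{with }j<j',\ a<b.
    \]
    With $l=j'-j$, this says that $g^af^l=g^b$ near $p$, and hence on the whole sphere.

    This identity shows that $J(g)$ is completely invariant under $f^l$, so $J(f)\subset J(g)$. It also gives $g^af^{kl}=g^{a+k(b-a)}$ for all $k\geq1$. So the iterates of $g$ are normal wherever those of $f$ are, and $J(g)\subset J(f)$.
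\end{proof}

\end{document}
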